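\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fe}{\mathfrak e}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
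\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title{Mock theta functions of depth two and the phases of singular moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every unary theta function is, up to a constant, the shadow of a mock modular form with algebraic coefficients. We show that this fails in depth two, and we determine what takes its place. For any two unary theta functions of weight $\frac32$, we construct a depth two form of weight one with these iterated shadows whose coefficients are $\frac1{2\pi}$ times the arguments of algebraic numbers of absolute value one. We factor these numbers at all but finitely many primes, and show that the field they generate contains every ring class field. It follows that a mock theta function of depth two is either built from Hecke-type triple sums and classical mock theta functions, or has transcendental coefficients.
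\end{abstract}

\maketitle

\section{Introduction and statement of results}

By the work of Zwegers \cite{Z}, Ramanujan's mock theta functions are mock modular forms whose shadows are unary theta functions. Conversely, every unary theta function is proportional to the shadow of a form with algebraic coefficients (see \cite{BS}). Other shadows lead to transcendental coefficients of arithmetic interest. In weight $\frac12$, Bruinier and Ono \cite{BO} related them to Heegner points. In weight one, Duke and Li \cite{DL}, Ehlen \cite{E}, and Viazovska \cite{V} showed that binary theta shadows give rise to numbers $\log|u|$, where $u$ is algebraic and factors in the manner of the differences of singular moduli \cite{GZ}.

Answering a question of Andrews, Dixit, Schultz, and Yee \cite{ADSY}, Bringmann, Jennings-Shaffer, and Mahlburg \cite{BJM} found an overpartition generating function $\bar P_\omega(q)$ that lies one step beyond this theory. They wrote it in terms of a triple sum of signature $(1,2)$ and completed it to a weight one form $\widehat P_\omega$ of \emph{depth two}. To explain this term, let $\tau=u+iv$, $q:=e^{2\pi i\tau}$, and $L:=-2iv^2\frac{\partial}{\partial\overline\tau}$. Then $\widehat F=\widehat P_\omega$ solves a system
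\begin{equation}\label{E:system}
L\widehat F=\sum_j v^{\frac32}\,\overline{g_j}\,\widehat F_j+\sum_j v^{\frac12}\,\overline{h_j}\,M_j,
\qquad
L\widehat F_j=\sum_k v^{\frac32}\,\overline{g_k}\,M_{jk},
\end{equation}
in which the $g_j$ and $h_j$ are unary theta functions of weights $\frac32$ and $\frac12$, and the $M_j$ and $M_{jk}$ are weakly holomorphic modular forms. We call the holomorphic part $F$ of a modular solution of \eqref{E:system} a \emph{mock theta function of depth at most two}; see Section \ref{S:depth} for details.

Forms of higher depth have since been constructed from indefinite theta series of arbitrary signature \cite{ABMP,FK,N}, and such series solve the anomaly equations of enumerative geometry \cite{AB}. A second construction, by coupling Eisenstein series, was given recently by Bringmann and Nazaroglu \cite{BN}. It is natural to ask whether every system \eqref{E:system} is solved by indefinite theta series, as happens for $\bar P_\omega$, and if not, what kind of numbers the coefficients of $F$ are. In this paper we answer both questions.

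We need some notation. For a finite-dimensional $\Q$-vector space $V$, let $\cS(V)$ be the space of $\Q$-valued functions on $V$ that are supported on one lattice and periodic under another. We regard these also as functions on the finite adeles of $V$. Let $\cG$ be the $\Q$-span of the series
\[
g_{a,\psi}(\tau):=\sum_{x\in\Q}\psi(x)\sqrt a\,x\,q^{ax^2}\qquad(a\in\Q^+,\ \psi\in\cS(\Q)\text{ odd}),
\]
and let $\cM$ be the ring generated by the weakly holomorphic modular forms of weight in $\frac12\Z$ on congruence subgroups. Taking $g_j\in\cG$ in \eqref{E:system}, we call
\[
\Sigma:=\sum_{j,k}M_{jk}\otimes g_j\otimes g_k\in\cM\otimes\cG\otimes\cG
\]
a \emph{symbol} of $F$. All tensor products are over $\Q$, and we write elements of $\cG\otimes\cG$ as series in two variables $q_1,q_2$.

For an imaginary quadratic field $K\subset\C$, $b\in\Q^+$, and $\phi\in\cS(K)$, put
\begin{equation}\label{E:bracket}
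[\phi]:=\sum_{x\in K}\phi(x)\,y_1y_2\,q_1^{y_1^2}q_2^{y_2^2}\in\cG\otimes\cG,
\qquad\text{where } y_2+iy_1=\sqrt b\,x.
\end{equation}
We call $\phi$ \emph{odd} if $\phi(\overline x)=-\phi(x)$ and $\phi(-x)=\phi(x)$; only the odd part of $\phi$ contributes to $[\phi]$. These tensors span $\cG\otimes\cG$. Indeed, $g_{a,\psi_1}\otimes g_{b,\psi_2}=[\phi]$ for $K=\Q(\sqrt{-ab})$ and $\phi(x_2+x_1\sqrt{-a/b})=\psi_1(x_1)\psi_2(x_2)$.

Let $\widehat K^\times$ be the group of finite ideles, and let $\Nm(x)$ be the norm of the ideal of $x\in\widehat K^\times$. We normalize the Artin isomorphism $\widehat K^\times/K^\times\cong\Gal(K^{\rm ab}/K)$ so that uniformizers correspond to arithmetic Frobenius elements. Complex conjugation is denoted by $\iota$. For a prime $\fP\mid\ell$ of $\Qb$, we let $\Fr_\fP\in\Gal(\Qb/\Q)$ be a Frobenius element and normalize $\ord_\fP(\ell)=1$. Our main result is the following.

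\begin{theorem}\label{T:phase}
Let $K$ and $b$ be as above, and let $\phi\in\cS(K)$ be odd. There exist a ray class field $H$ of $K$ and a mock theta function $F_\phi=\sum_nc(n)q^n$ of weight one and depth at most two, with symbol $1\otimes[\phi]$, such that the following hold.

\noindent\textnormal{i)} Every $c(n)$ is real, and a positive power of $u(n):=e^{2\pi ic(n)}$ lies in $H$.

\noindent\textnormal{ii)} Let $\ell$ be a sufficiently large prime and $\fP\mid\ell$. If $\ell$ splits in $K$, then $\ord_\fP(u(n))=0$ for all $n$. If $\ell$ is inert in $K$, and $s\in\widehat K^\times$ has Artin symbol $\Fr_\fP\circ\,\iota$, then
\begin{equation}\label{E:factor}
\sum_n\ord_\fP(u(n))\,q^n=-\sum_{x\in K^\times s^{-1}}\phi(x)\left(1+\ord_\ell(x)\right)q^{\ell b\Nm(x)}.
\end{equation}
\end{theorem}

The numbers $u(n)$ are built from CM values of Borcherds products. Thus, in weight one, forms of depth one record the absolute values of such numbers, and forms of depth two record their arguments. The arguments alone suffice for the construction of class fields.

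\begin{corollary}\label{C:class}
For every ring class field $H'$ of $K$, there are finitely many numbers $u_1,\dots,u_r$ among the $u(n)$ attached to odd $\phi\in\cS(K)$ such that $H'\subset K(u_1^m,\dots,u_r^m)$ for all $m\geq1$.
\end{corollary}

Theorem \ref{T:phase} controls all solutions of \eqref{E:system}. By a \emph{Hecke-type triple sum} we mean a series $\sum_{\xi\in C}\varphi(\xi)q^{Q(\xi)}$, where $Q$ is a rational quadratic form of signature $(1,2)$, $\varphi\in\cS(\Q^3)$, and $C$ is a relatively open rational polyhedral cone whose closure lies in $\{Q>0\}\cup\{0\}$. Let $\cH$ be the $\cM$-module spanned by these sums and by the products of at most two classical mock theta functions (of weight $\frac12$ or $\frac32$).

Write a symbol as $\Sigma=\sum M(m_1,m_2)\sqrt{m_1m_2}\,q_1^{m_1}q_2^{m_2}$ with $M(m_1,m_2)\in\cM$. In analogy with the Dehn invariant of a polyhedron, set
\[
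\delta_\Sigma(n):=\sum_{m_1+m_2=n}M(m_1,m_2)\otimes\frac1\pi\arctan\sqrt{\frac{m_1}{m_2}}\in\cM\otimes\R.
\]
We say that $\Sigma$ is \emph{balanced} if there is a finite-dimensional $\Q$-subspace $\mathcal A\subset\R$ with $\delta_\Sigma(n)\in\cM\otimes\mathcal A$ for all $n$.

\begin{theorem}\label{T:dichotomy}
Let $F=\sum_nc(n)q^n$ be a mock theta function of any weight and of depth at most two, with symbol $\Sigma$. Let $d(X)$ be the dimension of the $\Qb$-span of the $c(n)$ with $n\leq X$.

\noindent\textnormal{i)} If $\Sigma$ is balanced, then $F\in\cH$, and $d(X)$ is bounded.

\noindent\textnormal{ii)} If $\Sigma$ is not balanced, then $d(X)\asymp X/\log X$ as $X\to\infty$.

\noindent In particular, if the coefficients of $F$ are algebraic, then $F\in\cH$.
\end{theorem}

The symbol of $\widehat P_\omega$ is a multiple of $\eta(4\tau)^3\otimes\eta(4\tau)^3$, which is symmetric and hence balanced. On the other hand, let $\widehat f$ be the completion of $q^{-\frac1{24}}f(q)$, where $f$ is Ramanujan's third order mock theta function. We show at the end of the paper that the similar looking equation
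\begin{equation}\label{E:example}
L\widehat F=v^{\frac32}\,\overline{\eta^3}\,\widehat f
\end{equation}
is not balanced. Hence none of its modular solutions is the completion of a counting function.

\begin{remark}
Our method owes much to earlier work. The passage from Borcherds products to generating series by Serre duality is due to Borcherds \cite{B2}, and its use for CM values follows Ehlen \cite{E}. The valuations are computed as in Gross and Zagier \cite{GZ}. Bruinier, Funke, Imamo\=glu, and Li \cite{BFIL} showed that winding numbers of closed geodesics form a mixed mock modular form of weight $\frac32$, and Funke and Kudla \cite{FK} completed theta series of polygons by integrating theta forms. Here we fix one geodesic ray, from a CM point to a cusp, and let the Borcherds product vary. The endpoint at the CM point is what produces depth two.

We do not treat systems in which theta functions of weight $\frac12$ occur in the symbol, as they do in \cite{BN}, and we do not determine the valuations at the finitely many primes excluded in Theorem \ref{T:phase}.
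\end{remark}

Section 2 collects the facts that we use about mock theta functions, Borcherds products, and logarithms. In Section 3 we attach a form of depth two to a geodesic segment. Theorem \ref{T:phase} and Corollary \ref{C:class} are proved in Section 4, and Theorem \ref{T:dichotomy} in Section 5.

\section{Preliminaries}

\subsection{Mock theta functions of depth two}\label{S:depth}
Suppose that smooth functions $\widehat F$ and $\widehat F_j$ transform with weights $k$ and $k-\frac12$ on a congruence subgroup and satisfy \eqref{E:system}, where $M_j$ and $M_{jk}$ have weights $k-\frac32$ and $k-1$. At each cusp, each of these functions has an expansion $\sum_nc(n,v)q^n$. We require that the limits $c(n):=\lim_{v\to\infty}c(n,v)$ vanish for $n\ll0$. Integrating \eqref{E:system} termwise, first for $\widehat F_j$ and then for $\widehat F$, shows that these limits exist, and that for some $C$, all $\varepsilon>0$, and $v\geq1$,
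\begin{equation}\label{E:bound}
c(n,v)\ll_\varepsilon e^{\varepsilon|n|}e^{-4\pi v\max(0,-n-C)}.
\end{equation}

\begin{definition}
The series $F:=\sum_nc(n)q^n$ attached to $\widehat F$ at $i\infty$ is its \emph{holomorphic part}, and is called a \emph{mock theta function of weight $k$ and depth at most two}.
\end{definition}

By \eqref{E:bound}, $F(\tau)=\lim_{y\to\infty}\sum_nc(n,y)q^n$, so taking holomorphic parts respects products. We do not need to know that $F$ determines its symbol; our statements hold for the symbol of any presentation \eqref{E:system}. Recall also that $\cM$ is spanned over $\C$ by forms with rational coefficients.

\begin{lemma}\label{L:sym}
If $F$ has a symbol that is symmetric in its last two factors, then $F\in\cH$. The coefficients of any element of $\cH$ span a finite-dimensional $\Q$-vector space.
\end{lemma}

\begin{proof}
By \cite[Section 4]{BS}, the unary theta functions of weights $\frac12$ and $\frac32$ are spanned by shadows of mock modular forms with rational coefficients. Two forms with the same shadow differ by an element of $\cM$, which gives the second claim.

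For the first, take the $g_j$ linearly independent and choose harmonic $\widehat f_j$ with $L\widehat f_j=v^{\frac32}\overline{g_j}$. The product $\widehat f_j\widehat f_k$ has symbol $g_j\otimes g_k+g_k\otimes g_j$. After subtracting $\frac12\sum M_{jk}\widehat f_j\widehat f_k$, we therefore have $L\widehat F_j=0$, so $\widehat F_j\in\cM$. Subtracting $\sum\widehat F_j\widehat f_j$ and the analogous terms for the $h_j$ leaves an element of $\cM$.
\end{proof}

\subsection{Borcherds products}\label{S:Bor}
Let $(U,Q)$ be a rational quadratic space of signature $(1,2)$. Let $\Lambda\subset U$ be an even lattice with dual $\Lambda'$, and let $\rho$ be its Weil representation on $\C[\Lambda'/\Lambda]$, with standard basis $\fe_\mu$ and standard bilinear pairing $\langle\,,\rangle$. The positive lines in $U\otimes\R$ form a hyperbolic plane $\D$, on which we fix one of the two complex structures. We write $z_\xi\in\D$ for the line through a positive vector $\xi$. If $\xi_{z^\perp}$ denotes the projection to $z^\perp$, then Siegel's theta function
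\[
\Theta(\tau,z):=v\sum_{\xi\in\Lambda'}q^{Q(\xi)}e^{4\pi vQ(\xi_{z^\perp})}\fe_\xi
\]
has weight $-\frac12$ and type $\rho$. We write $\int^{\rm reg}$ for the limit, as $Y\to\infty$, of the integral with respect to $v^{-2}\,du\,dv$ over the part $v\leq Y$ of the standard fundamental domain.

\begin{lemma}[{\cite[Theorem 13.3]{B1}, \cite[Theorem A]{HM}}]\label{L:Bor}
Let $G=\sum a(n,\mu)q^n\fe_\mu\in M^!_{1/2}(\overline\rho)$ have rational coefficients and $a(0,0)=0$. After replacing $G$ by a positive integral multiple, there is a meromorphic function $\Psi_G$ on $\D$ with
\[
\operatorname{div}(\Psi_G)=\frac12\sum_{\xi\in\Lambda',\,Q(\xi)>0}a(-Q(\xi),\xi)\,z_\xi,
\qquad
-4\log|\Psi_G(z)|=\int^{\rm reg}\langle G,\Theta(\cdot,z)\rangle
\]
for $z$ outside the divisor. It is a rational function on the compactified quotient of $\D$ by any congruence group acting trivially on $\Lambda'/\Lambda$.
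\end{lemma}

We call such multiples $G$ \emph{admissible}. Consider formal series $W=\sum_{n\gg-\infty}w(n,\mu)q^n\fe_\mu$ with $n\equiv Q(\mu)\pmod 1$ and $w(n,-\mu)=w(n,\mu)$, and let $\{G,W\}$ be the constant term of $\langle G,W\rangle$.

\begin{lemma}\label{L:Serre}
If $\{G,W\}=0$ for all $G\in M^!_{1/2}(\overline\rho)$ with rational coefficients, then $W\in M^!_{3/2}(\rho)$. If moreover $w(n,\mu)=0$ for $n\leq\frac18$, then $W=0$.
\end{lemma}

\begin{proof}
The forms with rational coefficients span $M^!_{1/2}(\overline\rho)$ by \cite{Mc}. The first claim is then \cite[Theorem 3.1]{B2}, applied to $\Delta^mW$ for large $m$. For the second, apply the maximum principle to the weight zero form $W/\eta^3$.
\end{proof}

\subsection{Logarithms of algebraic numbers}
Let $\cP$ be the $\Q$-vector space of real $t$ for which $e^{2\pi it}$ is algebraic, and let $\cP_H$ be the subspace where a positive power of $e^{2\pi it}$ lies in $H$. The map $\nu_\fP(t):=\ord_\fP(e^{2\pi it})$ is a linear form on $\cP$, which we apply to $q$-series coefficientwise. By Baker's theorem \cite[Theorem 2.1]{Ba}, the natural map $\Qb\otimes\cP\to\C$ is injective. Hence $\nu_\fP$ extends $\Qb$-linearly to its image $\Qb\cP$. We also need the following theorem of Roy \cite{R} (see also the introduction of \cite{RW}).

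\begin{lemma}\label{L:Roy}
Let $\mathcal L$ be the $\Qb$-span of $1$ and the logarithms of algebraic numbers. If a subspace $\mathcal V\subset\C^r$ satisfies $\mathcal V\cap\Qb^r=0$, then $\dim_{\Qb}(\mathcal V\cap\mathcal L^r)\leq r\dim_\C(\mathcal V)$.
\end{lemma}

\section{Forms of depth two attached to geodesic segments}

We keep the notation of Section \ref{S:Bor}. A point or geodesic of $\D$ is \emph{rational} if it comes from a line or plane in $U$. Let $I=\{z_t:0\leq t\leq T\}$ be a segment of a rational geodesic, parametrized by arc length. Choose coordinates with $Q=y_0^2-y_1^2-y_2^2$ such that $z_t$ is spanned by $(\cosh t,0,\sinh t)$, and such that $(1,\varepsilon,0)$ lies to the left of $I$ for small $\varepsilon>0$. Put
\[
y_0(t):=y_0\cosh t-y_2\sinh t,\qquad y_2(t):=y_2\cosh t-y_0\sinh t.
\]
Since the geodesic is rational, $y_1$ takes a discrete set of values on $\Lambda'$. We allow $T=\infty$ if the plane $y_1=0$ is isotropic over $\Q$. With $\partial_n$ the derivative along the left normal, define
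\[
\Xi_I(\tau):=\frac1{8\pi}\int_0^T\partial_n\Theta(\tau,z_t)\,dt.
\]
This has weight $-\frac12$ and type $\rho$. A normal displacement by $\varepsilon$ changes $y_1$ by $-\varepsilon y_0(t)$ to first order, so
\[
\partial_n\Theta(\tau,z_t)=8\pi v^2\sum_{\xi\in\Lambda'}y_0(t)y_1e^{-4\pi v\left(y_1^2+y_2(t)^2\right)}q^{Q(\xi)}\fe_\xi.
\]
Let $E(w):=2\int_0^we^{-\pi t^2}dt$. Since $y_2'(t)=-y_0(t)$, we obtain for $T<\infty$
\begin{equation}\label{E:Xi}
\Xi_I(\tau)=\frac{v^{\frac32}}4\sum_{\xi\in\Lambda'}y_1\overline q^{\,y_1^2}\left(E\left(2\sqrt v\,y_2\right)-E\left(2\sqrt v\,y_2(T)\right)\right)q^{y_0^2-y_2^2}\fe_\xi.
\end{equation}

\begin{lemma}\label{L:wind}
The integral defining $\Xi_I$ also converges for $T=\infty$. For every admissible $G$,
\begin{equation}\label{E:wind}
\int^{\rm reg}\langle G,\Xi_I\rangle=\frac1{2\pi}\int_Id\arg\Psi_G,
\end{equation}
where zeros and poles of $\Psi_G$ are omitted from the path.
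\end{lemma}

\begin{proof}
First let $T<\infty$. Off the divisor, the Cauchy--Riemann equations and Lemma \ref{L:Bor} give
\[
\partial_t\arg\Psi_G=-\partial_n\log|\Psi_G|=\frac14\int^{\rm reg}\langle G,\partial_n\Theta\rangle.
\]
For $v\geq1$ only the constant Fourier term of the integrand contributes. It involves only vectors with $y_1\neq0$, so it decays exponentially in $v$, uniformly on $I$. We may therefore integrate over $t$, which gives \eqref{E:wind}.

Now let $T\to\infty$. For fixed $y_1$ and a fixed class in $\Lambda'/\Lambda$, write the sum over $(y_0,y_2)$ in \eqref{E:Xi} as $\sum_m\epsilon_T(m,v)q^m$. We claim that each $\epsilon_T(m,v)$ converges, and that uniformly in $T$ and $v$,
\begin{equation}\label{E:eps}
\epsilon_T(m,v)\ll(1+|m|)e^{-4\pi v\max(0,-m)}.
\end{equation}
Since $y_0^2-y_2^2$ factors over $\Q$, there are $O(1+|m|)$ terms if $m\neq0$, and each converges. If $m<0$, then $y_2(t)$ has constant sign and $y_2(t)^2\geq|m|$, so $|E(w)-\sgn(w)|\leq e^{-\pi w^2}$ gives \eqref{E:eps}. The terms with $m=0$ lie on at most two arithmetic progressions, on which $y_2(T)=e^{\pm T}y_2$. For these, note that $\sum_{k\in\alpha+\Z}(E(\lambda k)-\sgn(k))$, ordered by $|k|$, is an alternating series with decreasing terms. It is thus bounded for $\lambda>0$. It tends to $0$ as $\lambda\to\infty$, and it has a limit as $\lambda\to0$ by the Euler--Maclaurin formula. This proves the claim.

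By \eqref{E:eps}, the series \eqref{E:Xi} converges boundedly on compact sets as $T\to\infty$. The coefficients of $G$ vanish for $n\ll0$ and are $O(e^{C\sqrt{|n|}})$, and $y_1\neq0$ in \eqref{E:Xi}. Hence the constant term of $\langle G,\Xi_I\rangle$ decays exponentially in $v$, uniformly in $T$. Dominated convergence gives \eqref{E:wind} for $T=\infty$.
\end{proof}

From now on suppose that $z_0$ is rational, and that $z_T$ is rational or $T=\infty$. For $\varphi:\Lambda'/\Lambda\to\Q$ and a rational point $z_t$, put
\[
\Sigma_t(\varphi):=\sum_{\xi\in\Lambda'}\varphi(\xi)\,q^{y_0(t)^2}\,y_1y_2(t)\,q_1^{y_1^2}q_2^{y_2(t)^2}\in\cM\otimes\cG\otimes\cG,
\]
and let $\Sigma_\infty(\varphi):=0$.

\begin{proposition}\label{P:W}
There is a function $\widehat W_I$ of weight $\frac32$ and type $\rho$ with $L\widehat W_I=\Xi_I$, whose holomorphic part $W_I$ has the following properties.

\noindent\textnormal{i)} For each $\varphi$, the series $\langle\varphi,W_I\rangle$ is a mock theta function of depth at most two, with symbol $\frac12(\Sigma_0(\varphi)-\Sigma_T(\varphi))$.

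\noindent\textnormal{ii)} For every admissible $G$, we have $\{G,W_I\}=\frac1{2\pi}\int_Id\arg\Psi_G$.
\end{proposition}

\begin{proof}
Write $\Xi_I=\sum_n\beta(n,v)q^n$. By \eqref{E:Xi} and \eqref{E:eps}, $\beta(n,v)$ is bounded by $e^{-4\pi v\max(\delta,-n)}$ for some $\delta>0$, up to polynomial factors. Thus $R:=-\sum_nq^n\int_v^\infty\beta(n,y)y^{-2}dy$ converges and satisfies $LR=\Xi_I$. Multiply $R$ by a smooth function of $v$ that is $0$ for $v\leq2$ and $1$ for $v\geq3$, and extend the result to a function $R_0$ of weight $\frac32$ and type $\rho$. Then $\Xi_I-LR_0$ has compact support modulo $\mathrm{SL}_2(\Z)$. The obstruction to writing it as $LR_1$ lies in the first cohomology of the bundle of modular forms, which vanishes once poles of large order are allowed at the cusp (as in the proof of \cite[Theorem 3.7]{BF}). We set $\widehat W_I:=R_0+R_1$.

For i), write $\varphi$ as a finite sum of products of functions on the plane $y_1=0$ and on its orthogonal complement. By \eqref{E:Xi}, $\langle\varphi,\Xi_I\rangle=\frac14\sum_jv^{\frac32}\overline{g_j}\,\widehat\vartheta_j$, where the $\widehat\vartheta_j$ are Zwegers' weight one theta functions of signature $(1,1)$ \cite[Chapter 2]{Z}, or their limits. For $T=\infty$, the limit is a holomorphic $q$-series plus a sum of terms $(E(2\sqrt v\,y_2)-\sgn(y_2))q^{y_0^2-y_2^2}$. In both cases the symbol follows from
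\[
L\left(E\left(2\sqrt v\,y\right)q^{-y^2}\right)=2v^{\frac32}y\,\overline q^{\,y^2}.
\]

Finally, Stokes' theorem and \eqref{E:bound} give
\[
\int^{\rm reg}\left\langle G,L\widehat W_I\right\rangle=\lim_{Y\to\infty}\int_0^1\left\langle G,\widehat W_I\right\rangle(u+iY)\,du=\{G,W_I\},
\]
so ii) follows from Lemma \ref{L:wind}.
\end{proof}

\section{Proof of Theorem \ref{T:phase}}\label{S:main}

Let $K=\Q(\sqrt{-d})$ have ring of integers $\cO$. We take for $U$ the space of $\Q$-linear endomorphisms of $K$ of trace zero, with $Q:=\frac bd\det$. Its elements are
\[
\xi=\sqrt{-d}\,(x_0+x\iota)\quad(x_0\in\Q,\ x\in K),\qquad Q(\xi)=b\left(x_0^2-|x|^2\right).
\]
Each positive line contains exactly one complex structure on $K\otimes\R$ with the usual orientation. Thus $\D$ parametrizes elliptic curves with homology lattice $\cO$, and we give it the corresponding complex structure. The point $z_0$ given by $x=0$ corresponds to $A:=\C/\cO$. To first order, the point $x/x_0=\varepsilon$ corresponds to the lattice $\{\lambda+\frac\varepsilon2\overline\lambda:\lambda\in\cO\}$, so $x/x_0$ is an oriented coordinate at $z_0$.

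Let $I$ be the ray $0\leq x/x_0<1$, which ends at a cusp $\kappa$. For this ray, $y_0=\sqrt b\,x_0$ and $y_2+iy_1=\sqrt b\,x$. Put
\[
\varphi(\xi):=\mathbf 1_\Z(x_0)\phi(x),\qquad\theta(\tau):=\sum_{n\in\Z}q^{bn^2},
\]
so that $\Sigma_0(\varphi)=\theta\otimes[\phi]$. Let $\Lambda$ be an even lattice of the form $m(U\cap\End_\Z(\cO))$, with $m$ so divisible that $\varphi$ is a function on $\Lambda'/\Lambda$. Choose $N\geq3$ with $N\Lambda'\subset\Lambda$ and divisible by $2dm$ and by the numerator and denominator of $b$. Then $\Gamma(N)\subset\mathrm{SL}_\Z(\cO)$ acts trivially on $\Lambda'/\Lambda$, so each $\Psi_G$ is a rational function on the modular curve $X(N)$. Let $H$ be the ray class field of $K$ modulo $N$.

The divisor of $\Psi_G$ has a modular description. On an elliptic curve with level $N$ structure, a quasi-endomorphism $\xi$ of trace zero acts on the Tate modules. We say that $\xi$ is \emph{special} if it is integral at the primes not dividing $N$, and lies in $\Lambda'\otimes\Z_p$ for $p\mid N$ with respect to bases lifting the level structure. A special $\xi$ has a well-defined class in $\Lambda'/\Lambda$, and we put $Q(\xi):=\frac bd\deg(\xi)$. By Lemma \ref{L:Bor}, the order of $\Psi_G$ at a non-cuspidal point $P$ is
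\begin{equation}\label{E:mult}
\ord_P(\Psi_G)=\frac12\sum_{\xi\text{ special on }P}a(-Q(\xi),\xi).
\end{equation}

The reflection $r:\xi\mapsto-\iota\xi\iota$ replaces $x$ by $\overline x$. It preserves $\Lambda$ and fixes $I$ pointwise. We call a vector-valued series \emph{odd} if $r$ multiplies it by $-1$. If $G$ is odd, then $a(n,\xi)=0$ whenever $x=0$. In particular $a(0,0)=0$, and $z_0$ does not lie on the divisor of $\Psi_G$.

\begin{lemma}\label{L:alg}
For odd admissible $G$, the function $\Psi_G$ is finite and non-zero at $\kappa$, and
\[
e^{2\pi i\{G,W_I\}}=\frac{\Psi_G(\kappa)}{\Psi_G(z_0)}\in H.
\]
\end{lemma}

\begin{proof}
The theta integral in Lemma \ref{L:Bor} changes sign under $r$, so $|\Psi_G|=1$ on $I$. This gives the first claim, and the identity follows from Proposition \ref{P:W} ii). The cusps of $X(N)$ are rational over $\Q(\zeta_N)$. By \eqref{E:mult}, the divisor of $\Psi_G$ is therefore defined over $\Q(\zeta_N)$, and so is a constant multiple of $\Psi_G$. Finally $\zeta_N\in H$, and $z_0$ is rational over $H$ by the theory of complex multiplication.
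\end{proof}

We next compute the valuations of these numbers. Let $\ell\nmid N$ and $\fP\mid\ell$, and let $\overline A$ be the reduction of $A$ at $\fP$, with its level structure. If $\ell$ is inert, let $s$ be as in Theorem \ref{T:phase} and define
\[
J_\fP:=\sum_{x_0\in\Q,\ x\in K^\times s^{-1}}\left(1+\ord_\ell(x)\right)q^{b\left(x_0^2+\ell\Nm(x)\right)}\fe_{\sqrt{-d}(x_0+x\iota)}.
\]
Here the sum is restricted to the pairs for which $\sqrt{-d}(x_0+x\iota)\in\Lambda'\otimes\widehat\Z$. If $\ell$ splits, put $J_\fP:=0$.

\begin{lemma}\label{L:val}
For odd admissible $G$, we have $\nu_\fP(\{G,W_I\})=-\frac12\{G,J_\fP\}$.
\end{lemma}

\begin{proof}
The curve $X(N)$ has a smooth proper model at $\fP$ with irreducible special fibre. Its cusps are disjoint from each other and from all CM points, since the latter have good reduction. By Lemma \ref{L:alg}, it follows that
\begin{equation}\label{E:int}
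\nu_\fP(\{G,W_I\})=-\sum_P\ord_P(\Psi_G)\,\ord_\fP\left(t(P)-t(z_0)\right),
\end{equation}
where $P\neq z_0$ runs over the points with reduction $\overline A$, and $t$ is a parameter on the deformation space of $\overline A$ over $W(\overline{\mathbb F}_\ell)$. Special quasi-endomorphisms of $P$ reduce to special quasi-endomorphisms of $\overline A$ with the same degree and class. If $\ell$ splits, then these all lie in $K$. They do not contribute to \eqref{E:mult}, so \eqref{E:int} vanishes.

Now let $\ell$ be inert. We first determine $\End(\overline A)\otimes\Q$. Complex conjugation identifies $A^\iota$ with $A$ and acts on its torsion $K/\cO$ by $\iota$. Apply the main theorem of complex multiplication \cite[Theorem 5.4]{Sh} to $\Fr_\fP\circ\,\iota$. It identifies $A^{\Fr_\fP}$ with $\C/s^{-1}\cO$ in such a way that $\Fr_\fP$ acts on torsion points by $s^{-1}\iota$. The identity of $\C$ gives a quasi-isogeny $A^{\Fr_\fP}\to A$ of degree $\Nm(s)^{-1}$. Let $j$ be the composite of its reduction with the Frobenius isogeny of $\overline A$. Then $j$ has degree $\ell\Nm(s)^{-1}$ and acts by $s^{-1}\iota$ on the Tate modules away from $\ell$. Hence $\End(\overline A)\otimes\Q=K\oplus Kj$, and its elements of trace zero outside $K$ are
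\[
\xi=\sqrt{-d}\,(x_0+\alpha j),\qquad Q(\xi)=b\left(x_0^2+\ell\Nm(x)\right),\qquad x:=\alpha s^{-1}\in K^\times s^{-1}.
\]
Such a $\xi$ is integral at $\ell$ exactly if $x_0$ and $x$ are. Thus the special ones are those indexing $J_\fP$.

For each of them, the locus in the deformation space to which $\xi$ lifts is a finite flat divisor $f_\xi(t)=0$ with reduced generic fibre, namely a sum of quasi-canonical divisors (see \cite{G} and \cite[Section 7.7]{KRY}). Substituting \eqref{E:mult} into \eqref{E:int} and summing first over the roots of $f_\xi$ gives
\[
\nu_\fP(\{G,W_I\})=-\frac12\sum_\xi a(-Q(\xi),\xi)\,\ord_\fP\left(f_\xi(t(z_0))\right).
\]
The last valuation is the largest $k$ such that $\xi$ lifts to $A$ modulo $\ell^k$. Now $A$ is the canonical lifting of $\overline A$. By Gross \cite[Proposition 3.3]{G}, its endomorphism ring modulo $\ell^k$ is, locally at $\ell$, equal to $\cO+\ell^{k-1}\End(\overline A)$. Therefore $k=1+\ord_\ell(x)$, as claimed.
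\end{proof}

\begin{proof}[Proof of Theorem \ref{T:phase}]
By \eqref{E:Xi}, $\Xi_I$ is odd, so we may replace $\widehat W_I$ by its odd part. Then $\{G,W_I\}$ depends only on the odd part of $G$, and by Lemma \ref{L:alg} it lies in $\cP_H$ for every $G$ with rational coefficients. Choose a $\Q$-linear projection $\lambda:\C\to\cP_H$ and apply it to the coefficients of $W_I$. For all such $G$,
\[
\{G,\lambda(W_I)\}=\lambda(\{G,W_I\})=\{G,W_I\}.
\]
By Lemma \ref{L:Serre}, $\lambda(W_I)-W_I$ is a weakly holomorphic modular form. Adding it to $\widehat W_I$, we may assume that all coefficients of $W_I$ lie in $\cP_H$.

The function $\theta$ has no zeros in the upper half-plane, and $1/\theta$ has integer coefficients. Hence
\[
F_\phi:=\frac{2\langle\varphi,W_I\rangle}\theta
\]
has weight one, has symbol $1\otimes[\phi]$ by Proposition \ref{P:W}, and satisfies i).

Let $J_\fP^-$ be the odd part of $J_\fP$. By Lemma \ref{L:val}, the series $\nu_\fP(W_I)+\frac12J_\fP^-$ pairs to zero with every rational $G$. For large $\ell$, the finitely many coefficients of $W_I$ with $n\leq\frac18$ are killed by $\nu_\fP$. Moreover the exponents of $J_\fP$ are $\gg\ell$. Lemma \ref{L:Serre} thus gives $\nu_\fP(W_I)=-\frac12J_\fP^-$. Pairing with the odd function $\varphi$ and multiplying by $2/\theta$ yields ii).
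\end{proof}

It is convenient to name the sums that occur in \eqref{E:factor}. Let $K^1$ and $\widehat K^1$ be the groups of elements $x$ with $x\overline x=1$. An orbit $K^1x$ with $x\in\widehat K^\times$ meets every compact subset of $\widehat K$ in a finite set, so we may put
\[
O_\phi(x):=\sum_{\gamma\in K^1}\phi(\gamma x).
\]
If $\sigma\in\Gal(\Qb/K)$ restricts to the Artin symbol of $s$, let
\[
\vartheta_\phi(\sigma):=\sum_{x\in K^\times s^{-1}}\phi(x)q^{b\Nm(x)},
\]
and let $\vartheta_\phi(\sigma):=0$ for all other $\sigma\in\Gal(\Qb/\Q)$. This is a locally constant function of $\sigma$. For $x\in K^\times s^{-1}$, its coefficient at $q^{b\Nm(x)}$ is $O_\phi(x)$. Theorem \ref{T:phase} ii) implies that, for fixed $n_0$ and all large $\ell$, whether split or inert,
\begin{equation}\label{E:lead}
\nu_\fP(F_\phi)(\tau)\ \text{ and }\ -\vartheta_\phi(\Fr_\fP\circ\,\iota)(\ell\tau)\ \text{ agree in all exponents }\leq\ell n_0.
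\end{equation}

\begin{proof}[Proof of Corollary \ref{C:class}]
The elements of $\Gal(\Qb/K)$ that fix a given $u(n)$ up to a root of unity form an open subgroup. By compactness, it suffices to show that an element $\sigma$ of all these subgroups fixes $H'$. Let $\sigma$ restrict to the Artin symbol of $t$, and put $\zeta:=\overline t/t$. We have $\nu_{\sigma\fP}(F_\phi)=\nu_\fP(F_\phi)$, and replacing $\fP$ by $\sigma\fP$ replaces $s^{-1}$ by $\zeta s^{-1}$. By \eqref{E:lead} and the Chebotarev density theorem, $O_\phi(\zeta x)=O_\phi(x)$ for all odd $\phi$ and all ideles $x$.

Suppose that $\zeta\notin K^1$. The map $x\mapsto x/\overline x$ is onto the infinite group $\widehat K^1/K^1$, so there is an idele $x$ outside the orbits of $\overline x$, $\zeta x$, and $\overline{\zeta x}$. If $\phi$ is the odd part of the indicator function of a small neighborhood of $x$, then $O_\phi(x)\neq0=O_\phi(\zeta x)$, a contradiction. Thus $\zeta\in K^1$. By Hilbert's Theorem 90, $t\in K^\times\widehat\Q^\times$, so $\sigma$ fixes every ring class field.
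\end{proof}

\section{Proof of Theorem \ref{T:dichotomy}}

For a line $l=\Q\alpha\subset K$, define $[\phi,l]$ by \eqref{E:bracket} with $y_2+iy_1=\sqrt b\,x|\alpha|/\alpha$. Let $\cB\subset\cG\otimes\cG$ be the span of all differences $[\phi,l]-[\phi,l']$, for all $K$, $b$, and $\phi$. We first show that these differences account for the triple sums.

\begin{proposition}\label{P:Hecke}
If $F$ has a symbol in $\cM\otimes\cB$, then $F\in\cH$.
\end{proposition}

\begin{proof}
Fix $\phi$ (not necessarily odd) and $l\neq l'$, and define $U$, $z_0$, $\varphi$, and $\theta$ as in Section \ref{S:main}. By Lemma \ref{L:sym}, and since $1/\theta\in\cM$, it suffices to find a mock theta function in $\cH$ whose symbol is $\pm\frac12\theta\otimes([\phi,l]-[\phi,l'])$ plus a symmetric tensor. A rotation by a right angle replaces $(y_1,y_2)$ by $\pm(-y_2,y_1)$. So if $l\perp l'$, then $[\phi,l]-[\phi,l']$ is itself symmetric, and there is nothing to prove.

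Otherwise $l$ and $l'$ give two rational rays from $z_0$ that enclose an acute angle. The perpendicular to the first ray at a sufficiently distant rational point is ultraparallel to the second geodesic, and their common perpendicular is rational. We obtain a compact quadrilateral with rational vertices, one of which is $z_0$, and with right angles at the other three. Orient its sides $I_1,\dots,I_4$ counterclockwise, and let $W:=\sum_jW_{I_j}$. By Proposition \ref{P:W} i), $\langle\varphi,W\rangle$ has a symbol of the required form, because each right angle contributes a symmetric tensor.

Let $\omega(z)$ be $1$ inside the quadrilateral, $\frac12$ on its open sides, $\frac1{2\pi}$ times the interior angle at its vertices, and $0$ outside. Put
\[
W':=\frac12\sum_{\xi\in\Lambda',\,Q(\xi)>0}\omega(z_\xi)q^{Q(\xi)}\fe_\xi.
\]
By Proposition \ref{P:W} ii) and the argument principle, every admissible $G$ satisfies
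\[
\{G,W\}=\sum_z\omega(z)\ord_z(\Psi_G)=\{G,W'\}.
\]
Thus $G\mapsto\{G,W-W'\}$ is a constant multiple of $G\mapsto a(0,0)$. By Lemma \ref{L:Serre}, $W-W'$ is a modular form plus a multiple of $\fe_0$. Since $\langle\varphi,W'\rangle$ is a linear combination of Hecke-type triple sums, $\langle\varphi,W\rangle\in\cH$.
\end{proof}

To recognize the elements of $\cB$, we use the following lemma.

\begin{lemma}\label{L:orbit}
If $O_\phi(x)=0$ for all $x\in\widehat K^\times$, then $\phi$ is a finite sum of functions $\psi(\gamma\,\cdot)-\psi$ with $\gamma\in K^1$ and $\psi\in\cS(K)$.
\end{lemma}

\begin{proof}
We may extend scalars to $\C$. The quotient of $\cS(K)$ by the span of these functions is a smooth representation of the compact abelian group $\widehat K^1/K^1$, so it is a direct sum of eigenspaces. Hence it suffices to show, for each character $\chi$ of this group, that $\phi$ is killed by every $\chi$-equivariant linear form.

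By assumption, $\int_{\widehat K^1}\phi(tx)\chi^{-1}(t)\,dt=0$ for all ideles $x$. For a large finite set $S$ of primes, $\phi$ is the product of a function $\phi_S$ on $\prod_{p\in S}K_p$ with the indicator functions of the $\cO_p$, $p\notin S$. Taking $x_p=1$ for $p\notin S$, we see that $\phi_S$ is killed by the tensor product of the local maps
\[
\psi\longmapsto\left(x\mapsto\int_{K_p^1}\psi(tx)\chi_p^{-1}(t)\,dt\right)\qquad\left(x\in K_p^\times,\ p\in S\right).
\]
So $\phi_S$ is a sum of pure tensors, each having a factor in one of the local kernels. It remains to show that an element $\psi$ of a local kernel is killed by all $\chi_p$-equivariant linear forms. By averaging, we may assume that $\psi$ transforms by $\chi_p$ under the maximal compact subgroup of $K_p^1$.

If $p$ does not split, then $K^1_p$ is compact and $\psi=0$. If $p$ splits, then $K_p=\Q_p^2$. Put $(B\psi)(x_1,x_2):=\chi_p^{-1}(p,p^{-1})\psi(px_1,p^{-1}x_2)$. Then $\sum_{k\in\Z}B^k\psi=0$ off the axes, so the locally finite sums
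\[
\sum_{k\geq0}B^k\psi\quad(x_2\neq0),\qquad-\sum_{k<0}B^k\psi\quad(x_1\neq0)
\]
glue to a locally constant function $\psi'$ on $\Q_p^2\setminus\{0\}$. The first vanishes for large $x_2$ and the second for large $x_1$. Near the origin, the first is independent of $x_1$ and the second of $x_2$, so $\psi'$ is constant there. Hence $\psi'$ extends to a locally constant function of compact support with $\psi=(1-B)\psi'$. This proves the lemma.
\end{proof}

If $b=b_0|\alpha|^2$, then the tensor $[\phi]$ formed with $b$ equals the tensor $[\phi(\alpha^{-1}\cdot),\Q\alpha]$ formed with $b_0$. Hence every symbol can be written as
\begin{equation}\label{E:normal}
\Sigma\equiv\sum_iM_i\otimes\sum_j[\phi_{ij}]\pmod{\cM\otimes\cB},
\end{equation}
where the $M_i$ are linearly independent and have rational coefficients, $\phi_{ij}\in\C\otimes\cS(K_j)$ is odd, and the binary quadratic spaces $(K_j,b_j|\cdot|^2)$ are pairwise non-isometric. We extend $F_\phi$, $O_\phi$, and $\vartheta_\phi$ to complex-valued $\phi$ by taking linear combinations.

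\begin{proposition}\label{P:bal}
For $\Sigma$ as in \eqref{E:normal}, the following are equivalent.

\noindent\textnormal{a)} The symbol $\Sigma$ is balanced.

\noindent\textnormal{b)} We have $\sum_j\vartheta_{\phi_{ij}}(\sigma)=0$ for all $i$ and all $\sigma\in\Gal(\Qb/\Q)$.

\noindent\textnormal{c)} We have $\Sigma\in\cM\otimes\cB$.
\end{proposition}

\begin{proof}
Modulo $\C\otimes\Q$, we have
\begin{equation}\label{E:delta}
\delta_{[\phi,\Q\alpha]}(n)\equiv\sum_{b|x|^2=n}\phi(x)\otimes\frac1\pi\arg\left(\frac x\alpha\right).
\end{equation}
Changing the line changes this by a multiple of a fixed angle, so c) implies a).

Assume a). By what we have just shown, we may ignore the part of $\Sigma$ in $\cM\otimes\cB$. All the angles lie in $\cP$, so $1\otimes\nu_\fP$ kills every $\delta_\Sigma(n)$ if $\fP$ lies above a large prime $p$. Fix $n_0$ and an odd $\phi$. By \eqref{E:delta},
\[
(1\otimes\nu_\fP)\left(\delta_{[\phi]}(pn_0)\right)=\sum_{b|x|^2=pn_0}\phi(x)\ord_\fP\left(x/\overline x\right).
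\]
For large inert $p$, this sum is empty. For large split $p$, it is twice the sum of $\phi(x)$ over the terms with $\ord_\fP(x)=1$. In that case $\Fr_\fP$ is the Artin symbol of a uniformizer $s$ at $\fP\cap K$, and $\phi(x)=\phi(xs^{-1})$ for these terms. In both cases we obtain twice the coefficient of $q^{n_0}$ in $\vartheta_\phi(\Fr_\fP)$. Now b) follows from the Chebotarev density theorem.

Assume b). Conjugation by an element $\sigma_0\notin\Gal(\Qb/K)$ replaces $s$ by $\overline s$. Since $\phi$ is odd, it follows that
\[
\vartheta_\phi\left(\sigma_0\sigma\sigma_0^{-1}\right)=\chi_K(\sigma_0)\vartheta_\phi(\sigma)
\]
for all $\sigma_0$, where $\chi_K$ is the quadratic character of $K$. Hence the contributions of different fields to b) vanish separately. For a fixed field, the exponents of $\vartheta_{\phi_{ij}}(\sigma)$ lie in the cosets $b_j\Nm(s)^{-1}\Nm(K^\times)$, which are disjoint. Thus every $\vartheta_{\phi_{ij}}$ vanishes, and so does every $O_{\phi_{ij}}$. Since $[\psi(\gamma\,\cdot)]=[\psi,\Q\gamma]$ for $\gamma\in K^1$, Lemma \ref{L:orbit} gives c).
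\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dichotomy}]
Part i) follows from Propositions \ref{P:bal} and \ref{P:Hecke} and Lemma \ref{L:sym}.

For ii), write $\phi_{ij}=\sum_{t=1}^r\lambda_t\phi_{tij}$ in \eqref{E:normal}, where the $\phi_{tij}$ are odd with algebraic values and $\lambda_1,\dots,\lambda_r\in\C$ are linearly independent over $\Qb$. Put
\[
F^{(t)}:=\sum_{i,j}M_iF_{\phi_{tij}}=:\sum_nw_t(n)q^n.
\]
Then $w_t(n)\in\Qb\cP$ by Theorem \ref{T:phase}, and $F-\sum_t\lambda_tF^{(t)}\in\cH$ by Proposition \ref{P:Hecke}. Let $d'(X)$ be the dimension of the $\Qb$-span of the vectors $(w_1(n),\dots,w_r(n))$ with $n\leq X$. Since $2\pi i\,\Qb\cP\subset\mathcal L$, Lemma \ref{L:Roy} shows that the map $(w_t)\mapsto\sum\lambda_tw_t$ has kernel of dimension at most $r(r-1)$ on this span. Together with Lemma \ref{L:sym}, this gives
\[
d(X)=d'(X)+O(1).
\]

By Theorem \ref{T:phase}, the numbers $u(n)$ with $n\leq X$ have powers that lie in a fixed number field and are units away from the primes $\ell\ll X$. The $S$-unit theorem gives $d'(X)\ll X/\log X$.

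For the lower bound, Proposition \ref{P:bal} provides an index $t$ and a non-empty open set $\Omega\subset\Gal(\Qb/\Q)$ on which the vector $(\sum_j\vartheta_{\phi_{tij}}(\sigma))_i$ is constant and non-zero. Let $(\alpha_i)_i\,q^{n_0}$ be its leading term, and let $e$ be the leading exponent of $\sum_i\alpha_iM_i\neq0$. A set of primes $\ell$ of positive density have a divisor $\fP$ with $\Fr_\fP\circ\,\iota\in\Omega$. For large such $\ell$, \eqref{E:lead} gives
\[
\nu_\fP\left(F^{(t)}\right)=\sum_iM_i\cdot\left(-\alpha_iq^{\ell n_0}+O\left(q^{\ell(n_0+\varepsilon)}\right)\right),
\]
with $\varepsilon>0$ independent of $\ell$. Hence $\nu_\fP(w_t(n))$ vanishes for $n<\ell n_0+e$, but not for $n=\ell n_0+e$. The numbers $w_t(\ell n_0+e)$ are therefore linearly independent over $\Qb$, and $d'(X)\gg X/\log X$.
\end{proof}

\begin{example}
We return to \eqref{E:example}. The shadow of $q^{-\frac1{24}}f(q)$ is proportional to $\sum_y\left(\frac{-12}y\right)yq^{\frac{y^2}{24}}$. So the symbol is a non-zero multiple of $[\phi]$, where $K=\Q(\sqrt{-3})$, $b=\frac1{24}$, and
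\[
\phi\left(y+x\sqrt{-3}\right)=\left(\frac{-4}x\right)\left(\frac{-12}y\right)\qquad(x,y\in\Z).
\]
The function $\alpha\mapsto\sum_{\epsilon\in\cO^\times}\phi(2\epsilon\alpha)$ is supported on the $\alpha\in\cO$ prime to $6$. It factors through
\[
\left(\cO/4\sqrt{-3}\right)^\times/\cO^\times=\left\{1,\beta,\overline\beta,7\right\},\qquad\beta:=\frac{5+\sqrt{-3}}2,
\]
where it takes the values $0,-4,4,0$. Since $K$ has class number one, we may take $s\in\widehat\cO^\times$. For a prime $\ell\equiv5\pmod{12}$, the action of $\Fr_\fP\circ\,\iota$ on $\zeta_{12}$ shows that $s\overline s\equiv7\pmod{12}$, so $s^{-1}$ lies in the class of $\beta$ or $\overline\beta$. Hence $\vartheta_\phi(\Fr_\fP\circ\,\iota)=\pm4q^{\frac16}+\cdots$, and $[\phi]$ is not balanced. Moreover, for all large primes $\ell\equiv5\pmod{12}$, the number $u(\frac\ell6)$ has valuation $\pm4$ at each prime above $\ell$. In particular $c(\frac\ell6)$ is irrational, and so it is transcendental by the Gelfond--Schneider theorem.
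\end{example}

\end{document}
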